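\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\subs}[1]{\medskip\refstepcounter{equation}\noindent{\bf(\theequation)\quad #1.}\ }
\newcommand{\rem}{\smallskip\noindent{\sf Remark.}\ }

\newcommand{\g}{\mathfrak g}
\newcommand{\be}{\mathfrak b}
\newcommand{\te}{\mathfrak t}
\newcommand{\ut}{\mathfrak u}
\newcommand{\n}{\mathfrak n}
\newcommand{\Ab}{\mathfrak{Ab}}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\hr}{\widehat\rho}
\newcommand{\hW}{\widehat W}
\newcommand{\ot}{\otimes}
\newcommand{\La}{\textstyle\bigwedge}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

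\title[]{Rootlets of Abelian ideals and Kostant's theorem in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\g$ be a complex simple Lie algebra with dual Coxeter number $h$, and let
$\Ab$ be the set of Abelian ideals of a Borel subalgebra $\be\subset\g$.
These ideals entered representation theory through a theorem of Kostant
\cite{Ko2,Ko3}. The eigenvalues of the Casimir element on $\La^p\g$ do not
exceed $p$. The eigenspace for $p$ is a sum of simple modules $V_I$, one for
each $p$-dimensional $I\in\Ab$, and it maps isomorphically onto the $p$-th
component of $\La\g/(d\g)$. The latter is the algebra of functions of an odd
variable $X\in\g$ subject to $[X,X]=0$. Peterson showed that
$\#\Ab=2^{\rk\g}$. Panyushev \cite{P} explained the poset structure of $\Ab$ by
attaching to each $I\neq\varnothing$ a long positive root $\tau(I)$, the
\emph{rootlet} of $I$; see also \cite{Su}.

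Much less is known for two odd variables. Let
\[
 A=\La(\g\oplus\g)\big/\bigl([X,X],\,[X,Y],\,[Y,Y]\bigr),
\]
and let $S=(X,Y)\in A$ be the quadratic invariant. Cachazo, Douglas, Seiberg and
Witten \cite{CDSW,W} conjectured that $A^\g=\C[S]/(S^h)$, and proved this for
the classical algebras. Etingof and Kac \cite{EK} settled $\mathbf G_2$. Using
Abelian ideals, Kumar \cite{Ku} proved uniformly that $S$ generates $A^\g$, and
Cederwall and Ferretti \cite{CF} treated the remaining exceptional algebras.
These theorems describe the trivial isotypic component of $A$. As far as I know,
Kostant's theorem itself has had no counterpart for $A$.

The purpose of this paper is to supply one. The Lie algebra
$\g\oplus\mathfrak{sl}_2$ acts on $A$, the second summand mixing $X$ and $Y$.
Write $c(\lambda)$ for the Casimir eigenvalue on $V(\lambda)$. We prove, without
using the classification, that

$\bullet$ if $V(\lambda)\ot\operatorname{Sym}^m\C^2$ occurs in $A$, then
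$m\le c(\lambda)$;

$\bullet$ equality holds exactly when $V(\lambda)=V_I$ and $m=\dim I$ for some
$I\in\Ab$, and the highest vectors of this type then form a cyclic
$\C[S]$-module;

$\bullet$ this module is $\C[S]/(S^{n(I)})$, where $n(I)=(\rho,\tau(I)^\vee)$ is
\emph{the height of the coroot of the rootlet} and $n(\varnothing)=h$.

\noindent See Theorem~\ref{main} and Corollary~\ref{spin}. So each of the
$2^{\rk\g}$ Abelian ideals carries a statement of
Cachazo--Douglas--Seiberg--Witten type, and the rootlet, which was defined
combinatorially, gives the exponent. The original conjecture is the statement
attached to the zero ideal. That case is known, and is recovered here rather
than used. I do not obtain the decomposition of $A$ away from the boundary
$m=c(\lambda)$.

The main tool is an acyclic module over $\g\ot t\C[t]$, constructed in
Section~\ref{s:acyclic}. It reduces the part of $A$ that is linear in $Y$ to
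the geometry of neighbouring alcoves, and the inequality follows in
Section~\ref{s:ineq}. The exponent is computed in Section~\ref{s:nil}. The upper
bound comes from the minimal ideals of \cite{P}, and the lower bound from the
tensor square of the acyclic module. Section~\ref{s:ex} contains examples. The
use of the Garland--Lepowsky theorem in this subject is due to Kostant
\cite{Ko4} and Kumar \cite{Ku}.

\section{Preliminaries on Abelian ideals}

\subs{Main notation}
Fix a Cartan subalgebra $\te\subset\be$. The symbols $\Delta$, $\Delta^+$,
$\Pi=\{\alpha_1,\dots,\alpha_r\}$, $W$, $\rho$ have their usual meaning,
$\theta$ is the highest root, and $e_\gamma$ is a root vector. We write
$(\ ,\ )$ for the Killing form and for the induced form on $\te^*$. Dual bases of
$\g$ are denoted by $\{x_i\}$, $\{x^i\}$. The Casimir element $\sum x_ix^i$ acts
on the simple module $V(\lambda)$ by $c(\lambda)=(\lambda,\lambda+2\rho)$. Thus
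$c(\theta)=1$, $(\theta,\theta)=1/h$ and $(\rho,\theta^\vee)=h-1$. Put
$\cH=\{\gamma\in\Delta^+\mid(\gamma,\theta)>0\}$. For $\gamma\in\cH\setminus\{\theta\}$
one has $(\gamma,\theta^\vee)=1$.

The real affine roots are $\gamma+k\delta$, and
$\widehat\Pi=\Pi\cup\{\alpha_0\}$ with $\alpha_0=\delta-\theta$. The affine Weyl
group $\hW$ has simple reflections $s_0,\dots,s_r$ and length function $l$. Let
$\hr$ be an affine weight extending $\rho$ such that $(\hr,\alpha_i^\vee)=1$ for
$0\le i\le r$. Then $(\hr,\delta)=1/2$.

For $w\in\hW$, let $\widehat N(w)$ be the set of positive affine roots made
negative by $w$. Define $\lambda_w\in\te^*$ and $d(w)\in\mathbb Z$ by
\[
 w^{-1}\hr=\hr-\sum_{\alpha\in\widehat N(w)}\alpha=\hr+\lambda_w-d(w)\delta .
\]
Comparing norms gives $d(w)=c(\lambda_w)$. Hence $\lambda_w$ determines $w$.
Call $w$ \emph{dominant} if $\lambda_w$ is dominant, and put
$V_w=V(\lambda_w)$ in that case. For dominant $w$,
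\begin{equation}\label{inv}
 \widehat N(w)=\{k\delta-\gamma\mid \gamma\in\Delta^+,\
 1\le k<2(\lambda_w+\rho,\gamma)\}.
\end{equation}
In particular $d(w)-l(w)=\sum_{k\delta-\gamma\in\widehat N(w)}(k-1)\ge0$.

\subs{Abelian ideals}
An Abelian ideal is identified with its set of roots $I\subset\Delta^+$. We put
$|I|=\sum_{\gamma\in I}\gamma$, $V_I=V(|I|)$ and
$e_I=\bigwedge_{\gamma\in I}e_\gamma$. A dominant $w$ is \emph{minuscule} if
$d(w)=l(w)$. By Peterson's theorem \cite{Ko3,CP}, the minuscule elements are the
elements $w_I$, $I\in\Ab$, determined by
$\widehat N(w_I)=\{\delta-\gamma\mid\gamma\in I\}$. Thus $\lambda_{w_I}=|I|$ and
$c(|I|)=\#I$. An \emph{elementary extension} of $I$ is an Abelian ideal
$I\cup\{\gamma\}$ with $\gamma\notin I$. We need three facts from
\cite[Sections 2 and 4]{P}.
\begin{itemize}
\item[\sf(P1)] If $I\ne\varnothing$, then $\tau(I):=w_I(2\delta-\theta)$ is a
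long root in $\Delta^+$.
\item[\sf(P2)] If $I\cup\{\gamma\}$ is an elementary extension of $I$, then
$w_I(\delta-\gamma)\in\widehat\Pi$.
\item[\sf(P3)] If $\varnothing\neq I\subset\cH$, then $w_I=w's_0$ with $w'\in W$.
\end{itemize}
The ideals in {\sf(P3)} are the minimal elements of the fibres of $\tau$.

\subs{Two classical theorems}
Let $B_p\subset\La^p\g\subset\g^{\ot p}$ consist of the skew tensors killed by
the bracket of two slots. Kostant \cite{Ko2,Ko3} proved that
\begin{equation}\label{kostant}
 B_p=\bigoplus_{\#I=p}V_I
\end{equation}
is the Casimir eigenspace of $\La^p\g$ for the eigenvalue $p$, with highest
vectors $e_I$, and that it is complementary to the ideal $(d\g)$.

Let $\ut=\g\ot t\C[t]$, graded by the degree in $t$. A subscript on a homology
group indicates this degree. Garland and Lepowsky \cite{GL} proved that
\begin{equation}\label{GL}
 H_k(\ut)_j=\bigoplus V_w\qquad(w\text{ dominant},\ l(w)=k,\ d(w)=j).
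\end{equation}

\section{The height of the rootlet}

Set $n(I)=(\rho,\tau(I)^\vee)$ for $I\ne\varnothing$, and $n(\varnothing)=h$.
Then $1\le n(I)\le h$. Let $I^*=-w_0(I)$, so that $V_{I^*}\simeq V_I^*$.

\begin{lem}\label{height}
\begin{itemize}
\item[\sf(i)] If $I\neq\varnothing$, then $n(I)=h+1-(|I|,\theta^\vee)$.
\item[\sf(ii)] For all $I$, one has $n(I)=n(I^*)=n(I\cap\cH)$.
\item[\sf(iii)] An elementary extension by $\gamma$ lowers $n$ by one if
$\gamma\in\cH$, and preserves $n$ otherwise.
\item[\sf(iv)] If $I\subset\cH$, then $I$ has at most one elementary extension by
a root outside $\cH$.
\end{itemize}
\end{lem}
\begin{proof}
We have $n(I)=(w_I^{-1}\hr,(2\delta-\theta)^\vee)=2h-(|I|+\rho,\theta^\vee)$,
which is (i). Since every non-empty ideal contains $\theta$, parts (ii) and (iii)
follow. In (iv) we may assume $I\ne\varnothing$. If $(\gamma,\theta)=0$, then
$w_I(\delta-\gamma)=\delta-w'\gamma$ by {\sf(P3)}. By {\sf(P2)} this root must be
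$\alpha_0$, which determines $\gamma$.
\end{proof}

\begin{lem}\label{neighbour}
If $\lambda_{w'}-\lambda_w=\beta\in\Delta$, then $w'=s_iw$ for some $i$, and
$\alpha_i=w(k\delta-\beta)$ for some integer $k$.
\end{lem}
\begin{proof}
Write $w'^{-1}\hr=w^{-1}\hr-\alpha$, where $\alpha=k\delta-\beta$. Equality of
norms gives $(\hr,w\alpha^\vee)=1$. So $w\alpha$ is a simple root $\alpha_i$, and
$w'^{-1}\hr=w^{-1}s_i\hr$.
\end{proof}

The next lemma says that an ideal with large $n(I)$ is far from the
non-minuscule elements.

\begin{lem}\label{far}
Let $w$ be dominant and not minuscule, and let $s\in\{1,2\}$. If $\lambda_w-|I|$
is a sum of at most $s$ roots, then $n(I)\le s$.
\end{lem}
\begin{proof}
By \eqref{inv}, $2(\lambda_w+\rho,\theta)>2$, that is,
$(\lambda_w+\rho,\theta^\vee)\ge2h+1$. Also
$(|I|,\theta^\vee)\le h+1-n(I)$, with equality only if $I\ne\varnothing$.
Assume $n(I)>s$. Then
\[
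 2s\ge(\lambda_w-|I|,\theta^\vee)\ge n(I)+1\ge s+2 .
\]
Hence $s=2$ and all these inequalities are equalities. So $I\ne\varnothing$,
$n(I)=3$, $\lambda_w=|I|+2\theta$ and $(w^{-1}\hr,(2\delta-\theta)^\vee)=-1$.
Reflecting $w^{-1}\hr$ in $2\delta-\theta$ produces an element $w'$ with
$\lambda_{w'}=|I|+\theta$. By Lemma~\ref{neighbour},
$w_I(k\delta-\theta)=\tau(I)+(k-2)\delta$ lies in $\widehat\Pi$ for some $k$. As
$\tau(I)\in\Delta^+$, this forces $\tau(I)\in\Pi$, contrary to $n(I)=3$.
\end{proof}

\begin{lem}\label{casimir}
If $w$ is dominant, then all Casimir eigenvalues on $V_w\ot(\g\oplus\C)$ are
greater than $l(w)-2$.
\end{lem}
\begin{proof}
Each highest weight has the form $\lambda_w-\beta$ with
$\beta\in\Delta\cup\{0\}$, and
\[
 c(\lambda_w-\beta)=d(w)-2(\lambda_w+\rho,\beta)+(\beta,\beta).
\]
If $\beta\notin\Delta^+$, this is at least $d(w)\geq l(w)$. Let
$\beta\in\Delta^+$ and $e=d(w)-l(w)$. If $2(\lambda_w+\rho,\beta)>e+2$, then
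$(e+2)\delta-\beta\in\widehat N(w)$, and this root alone contributes $e+1$ to
$d(w)-l(w)$. That is impossible. Therefore
$c(\lambda_w-\beta)\ge l(w)-2+(\beta,\beta)$.
\end{proof}

\section{The algebra $A$ and its dual}\label{s:dual}

By definition, $A$ is the quotient of $\La\g\ot\La\g=\La(\g\ot\C^2)$ by the ideal
generated by $\g\ot\operatorname{Sym}^2\C^2$. Explicitly, the generators are
$\sum[z,x_i]\wedge x^i$ in either factor and $\sum[z,x_i]\ot x^i$, where
$z\in\g$. The algebra is bigraded, $A=\bigoplus A^{p,q}$, and
$S=\sum x_i\ot x^i\in A^{1,1}$ is $\g\oplus\mathfrak{sl}_2$-invariant. We
identify $A^{p,0}$ with $B_p$, so that $V_I\subset A^{\#I,0}$.

\begin{thm}\label{main}
Let $p\ge q\ge0$.
\begin{itemize}
\item[\sf(i)] Every Casimir eigenvalue on $A^{p,q}$ is at least $p-q$.
\item[\sf(ii)] The eigenspace for $p-q$ is $\bigoplus_{\#I=p-q}S^qV_I$.
\item[\sf(iii)] For $I\in\Ab$, one has $S^qV_I\ne0$ if and only if $q<n(I)$.
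\end{itemize}
\end{thm}

Parts (i) and (ii) are established in Proposition~\ref{general}, and part (iii)
in Propositions~\ref{upper} and~\ref{lower}. We first draw two consequences.

\begin{cor}\label{spin}
If $V(\lambda)\ot\operatorname{Sym}^m\C^2$ occurs in $A$, then $m\le c(\lambda)$.
The highest vectors for which $m=c(\lambda)$ span
$\bigoplus_{I\in\Ab}\C[S]e_I$, and $\C[S]e_I\simeq\C[S]/(S^{n(I)})$. In
particular, $A^\g=\C[S]/(S^h)$.
\end{cor}
\begin{proof}
A highest vector of $\mathfrak{sl}_2$-weight $m$ lies in $\bigoplus_q A^{q+m,q}$.
Conversely, $S^qe_I$ is a highest vector for both algebras. Now apply the theorem.
For the last claim take $\lambda=0$.
\end{proof}

\begin{cor}
If $(\lambda,\theta^\vee)>2(h-k)$, then $S^k$ kills the $V(\lambda)$-isotypic
component of $A$.
\end{cor}
\begin{proof}
The algebra $A$ is spanned by the images of the modules $V_I\ot V_J$. Such an
image is killed by $S^k$ unless $n(I),n(J)>k$. In that case
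$(|I|+|J|,\theta^\vee)\le2(h-k)$, so $V(\lambda)$ does not occur in it.
\end{proof}

The proofs take place in the dual of $A$. For $1\le j\le q$, define two
equivariant operators on $\La^p\g\ot\g^{\ot q}$. On the element
$a_1\wedge\dots\wedge a_p\ot y_1\ot\dots\ot y_q$ they are given by
\begin{align*}
 b_j&=\sum_k(-1)^{k-1}\,a_1\wedge\dots\widehat{a_k}\dots\wedge a_p\ot
   y_1\ot\dots\ot[a_k,y_j]\ot\dots\ot y_q,\\
 \sigma_j&=\sum_k(-1)^{k-1}(a_k,y_j)\,a_1\wedge\dots\widehat{a_k}\dots\wedge a_p\ot
   y_1\ot\dots\widehat{y_j}\dots\ot y_q .
\end{align*}
Write $b=b_1$ and $\sigma=\sigma_1$. The Killing form identifies
$(A^{p,q})^*$ with
\[
 Z_{p,q}=\{T\in B_p\ot B_q\mid bT=0\}.
\]
By skew-symmetry, all the $b_j$ vanish on $Z_{p,q}$. Up to a non-zero factor,
$\sigma\colon Z_{p,q}\to Z_{p-1,q-1}$ is the transpose of multiplication by $S$.
Let $E_{p,q}\subset Z_{p,q}$ be the Casimir eigenspace for $p-q$. Since
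\eqref{kostant} is multiplicity free,
\begin{equation}\label{dual}
 S^qV_{I^*}\ne0\quad\Longleftrightarrow\quad V_I\subset\sigma^qE_{\#I+q,\,q}.
\end{equation}

Let $J=I\cup\{\gamma\}$ be an elementary extension, and let
$P_J\colon\La^{\#J}\g\to V_J$ be the equivariant projection. Define
\[
 \varphi_J\colon V_I\to V_J\ot\g,\qquad
 \varphi_J(u)=\sum_iP_J(x_i\wedge u)\ot x^i .
\]

\begin{lem}\label{phi}
\begin{itemize}
\item[\sf(i)] The maps $\varphi_J$ form a basis of $\Hom_\g(V_I,B_{\#I+1}\ot\g)$.
\item[\sf(ii)] If $\gamma\notin\cH$, then $b\varphi_J\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Suppose $V_I$ occurs in $V_J\ot\g$, where $\#J=\#I+1$. Then $|J|-|I|$ is a
root, and the multiplicity is one. By Lemma~\ref{neighbour}, $w_J=s_iw_I$. As
$w_J$ is longer, $J\supset I$. Finally, $\varphi_J\ne0$ because
$e_\gamma\wedge e_I=\pm e_J$.

(ii) Use the Hermitian form invariant under the compact form of $\g$. Choose
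$\{x_i\}$ orthonormal for it, with $x_i$ of weight $\beta_i$. Pair the first
factor of $b\varphi_J(e_I)$ with $e_I$ by the Hermitian form, and the second
factor with $\theta^\vee\in\te$ by the Killing form. Since
$([x_k,x^i],\theta^\vee)=(\beta_k,\theta^\vee)\delta_{ik}$, the result is
\[
 \sum_i(\beta_i,\theta^\vee)\,\|P_J(x_i\wedge e_I)\|^2 .
\]
If $P_J(x_i\wedge e_I)\ne0$, then $\gamma-\beta_i$ is a sum of positive roots or
zero. Hence $(\beta_i,\theta^\vee)\le(\gamma,\theta^\vee)=0$, and no summand is
positive. The kernel of $x\mapsto P_J(x\wedge e_I)$ is a proper $\be$-submodule
of $\g$, so it does not contain $e_{-\theta}$. The summand with
$\beta_i=-\theta$ is therefore negative.
\end{proof}

\section{An acyclic module}\label{s:acyclic}

For a $\g[t]$-module $N$, we abbreviate $H_k(\ut;N)$ to $H_k(N)$. It is the
homology of the complex $\La^k\ut\ot N$, whose differential is
\[
 \partial(a_1\wedge\dots\wedge a_k\ot v)=
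 \sum_{i<j}(-1)^{i+j}[a_i,a_j]\wedge\dots\widehat{a_i}\dots\widehat{a_j}\dots\ot v
 +\sum_i(-1)^i\dots\widehat{a_i}\dots\ot a_iv .
\]
We say that $N$ is \emph{acyclic} if $H_k(N)=0$ for all $k\ge0$.

\begin{lem}\label{filtr}
Let $N=\bigoplus_{j\in\mathbb Z}N_j$ be a graded $\g[t]$-module with
finite-dimensional components. The multiplicity of a simple $\g$-module in
$H_k(N)_p$ is at most its multiplicity in
\[
 \bigoplus_{w\ \mathrm{dominant},\ l(w)=k}V_w\ot N_{p-d(w)} .
\]
\end{lem}
\begin{proof}
The submodules $N_{\ge j}$ exhaust $N$, and $\ut$ acts trivially on their
successive quotients. For $j>p$, the complex of $N_{\ge j}$ vanishes in degree
$p$. Apply \eqref{GL} and the long exact sequences, and pass to the direct limit.
\end{proof}

Put $L=\g[t,t^{-1}]$. Let $f_1,\dots,f_r$ be the negative simple root vectors of
$\g$, and let $f_0=e_\theta t$. Let $\mathfrak s_i\subset L$ be the standard
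$\mathfrak{sl}_2$ containing $f_i$; thus $\mathfrak s_0$ is generated by
$e_\theta t$ and $e_{-\theta}t^{-1}$. An $L$-module is called \emph{integrable}
if it is locally finite over $\g$ and over $\mathfrak s_0$.

The following lemma is Demazure's argument for Bott's theorem \cite{D}, carried
over to $L$. Far-reaching results of this kind for evaluation modules are in
\cite{T,FGT}.

\begin{lem}\label{demazure}
Let $N$ be an integrable $L$-module. Every simple $\g$-submodule of $H_*(N)$ has
the form $V_w$, and there are isomorphisms
\[
 \Hom_\g(V_w,H_{k+l(w)}(N))\simeq H_k(N)^\g\qquad(k\in\mathbb Z)
\]
that are natural in $N$.
\end{lem}
\begin{proof}
Let $\n=\n^-\oplus\ut$, where $\n^-$ is spanned by the negative root vectors of
$\g$. By \cite{Ko1}, the $\te$-weights of $H_j(\n^-;V(\nu))$ are not dominant
for $j>0$. So the Hochschild--Serre spectral sequence identifies
$\Hom_\g(V(\lambda),H_k(N))$ with the weight space $H_k(\n;N)_\lambda$, for
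dominant $\lambda$.

Write $\n=\C f_i\oplus\n_i$, where $\n_i$ is the sum of the other affine root
spaces of $\n$. This is an ideal of $\n$, and it is normalised by
$\mathfrak s_i$. Hence $M_k=H_k(\n_i;N)$ is a locally finite
$\mathfrak s_i$-module, and we have an exact sequence
\[
 0\to H_0(\C f_i;M_k)\to H_k(\n;N)\to H_1(\C f_i;M_{k-1})\to0 .
\]
Let $\lambda$ be an integral weight. Put $m=(\lambda,\alpha_i^\vee)$ and
$s_i\cdot\lambda=\lambda-(m+1)\alpha_i$, reading $\alpha_0$ as $-\theta$. The
weights of the left-hand term satisfy $m\ge0$, and those of the right-hand term
satisfy $m\le-2$. So $H_*(\n;N)_\lambda=0$ if $m=-1$. If $m\ge0$, sending a
highest vector $v$ to $f_i\ot f_i^mv$ gives a natural isomorphism
\[
 H_k(\n;N)_\lambda\simeq H_{k+1}(\n;N)_{s_i\cdot\lambda}.
\]

The maps $s_i\cdot{}$ generate the $\hr$-shifted action of $\hW$, taken modulo
$\delta$. Every orbit contains a weight $\nu$ with $(\nu,\alpha_i^\vee)\ge-1$ for
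$0\le i\le r$. If equality holds for some $i$, the homology vanishes on the whole
orbit. Otherwise $\nu$ is dominant and $(\nu,\theta^\vee)\le0$, so $\nu=0$. The
orbit of $0$ consists of the weights $\lambda_w$. If $l(ws_i)>l(w)$, then
$(\lambda_w,\alpha_i^\vee)\ge0$ and $s_i\cdot\lambda_w=\lambda_{ws_i}$. The lemma
follows by composing the isomorphisms along a reduced word for $w$.
\end{proof}

Let $\cO=\C[t,t^{-1}]\kappa$, where $\kappa$ is a symbol of degree zero. We make
$\cL=L\oplus\cO$ an $L$-module by letting $L$ kill $\cO$ and setting
\[
 (xt^m)\cdot(yt^n)=[x,y]\,t^{m+n}+m\,(x,y)\,t^{m+n}\kappa .
\]
The module identity follows from the invariance of the Killing form and the
Leibniz rule for $t\,d/dt$. This module is graded and integrable, and
multiplication by $t$ is an automorphism of it. Consider the graded
$\g[t]$-modules
\[
 \cL^+=\g[t]\oplus t\C[t]\kappa\subset\cL,\qquad \cL^-=\cL/\cL^+ .
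\]
Thus $\cL^-_0=\C$, and $\cL^-_{-m}=\g\oplus\C$ for $m\ge1$.

\begin{prop}\label{acyclic}
The modules $\cL$, $\cL\ot\cL^-$ and $\cL^-\ot\cL$ are acyclic. In particular,
$H_k(\cL^+)_p\simeq H_{k+1}(\cL^-)_p$.
\end{prop}
\begin{proof}
By Lemma~\ref{demazure}, for $\cL$ it is enough to show that $H_*(\cL)^\g=0$. Use
the sequence $0\to\cO\to\cL\to L\to0$. By \eqref{GL}, $H_*(\cO)^\g=\cO$ sits in
homological degree $0$. We have $V_w\simeq\g$ only for $w=s_0$. So by
Lemma~\ref{filtr}, $H_k(L)^\g=0$ for $k\neq1$, and each graded component of
$H_1(L)^\g$ has dimension at most one. The connecting map takes the cycle
$\sum x_it\ot x^it^n$ to $-(\dim\g)\,t^{n+1}\kappa$. It is therefore bijective,
and $\cL$ is acyclic.

The module $\cL^-$ is the union of finite-dimensional submodules, each having a
filtration with trivial $\ut$-action on the quotients. Hence its tensor product
with an acyclic module is acyclic.
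\end{proof}

\section{The Casimir inequality}\label{s:ineq}

We begin with $q=1$. In degree $p$, the complex of $\cL^+$ vanishes above
homological degree $p$, and its $p$-th term is $\La^p(\g t)\ot\g$. For $T$ in this
term, the part of $\partial T$ that involves $\g t^2$ vanishes exactly when
$T\in B_p\ot\g$. In that case
\begin{equation}\label{boundary}
 \partial T=-(bT)\,t-(\sigma T)\,t\kappa .
\end{equation}

\begin{prop}\label{one}
Let $p\ge1$.
\begin{itemize}
\item[\sf(i)] The Casimir eigenvalues on $Z_{p,1}$ are at least $p-1$, and
$\sigma$ is injective on $E_{p,1}$.
\item[\sf(ii)] If $\#I=p-1$ and $n(I)\ge2$, then $V_I\subset\sigma E_{p,1}$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By \eqref{boundary} and Proposition~\ref{acyclic}, the kernel of $\sigma$ on
$Z_{p,1}$ is
\[
 H_p(\cL^+)_p\simeq H_{p+1}(\cL^-)_p .
\]
Lemmas~\ref{filtr} and~\ref{casimir} show that all Casimir eigenvalues on this
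space exceed $p-1$. On the image of $\sigma$, which lies in $B_{p-1}$, the
eigenvalue is $p-1$. Both claims follow.

(ii) For $u\in V_I$, the chain $u\ot t\kappa$ is a cycle. Its class lies in
$H_{p-1}(\cL^+)_p\simeq H_p(\cL^-)_p$. Suppose $V_I$ occurs in this space. Then
$V_I\subset V_w\ot\cL^-_{-m}$ for some dominant $w$ with $l(w)=p$ and $d(w)=p+m$.
Since $w\neq w_I$, the module $V_I$ lies in the summand $V_w\ot\g$. So $m\ge1$,
$w$ is not minuscule, and $\lambda_w-|I|$ is a root. This contradicts
Lemma~\ref{far}.

Hence $u\ot t\kappa=-\partial T(u)$, where $T$ can be chosen equivariant. By
\eqref{boundary}, $T(u)\in E_{p,1}$ and $\sigma T(u)=u$.
\end{proof}

\begin{prop}\label{general}
Let $p\ge q\ge1$. The Casimir eigenvalues on $Z_{p,q}$ are at least $p-q$.
Moreover,
\[
 E_{p,q}\subset E_{p,1}\ot\g^{\ot(q-1)},\qquad E_{p,q}\subset E_{p,q-1}\ot\g,
\]
and $\sigma^q\colon E_{p,q}\to B_{p-q}$ is injective.
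\end{prop}
\begin{proof}
On $B_p\ot\g^{\ot q}$, let $\Omega_j=\sum_ix_i\ot x^i$, with $x_i$ acting on $B_p$
and $x^i$ on the $j$-th slot. These operators are self-adjoint. The Casimir
element equals $p+1+2\Omega_1$ on $B_p\ot\g$, and it equals
\[
 p+q+2(\Omega_1+\dots+\Omega_q)\qquad\text{on }B_p\ot B_q .
\]
By Proposition~\ref{one}(i), $\Omega_1\ge-1$ on $Z_{p,1}$, and the eigenspace for
$-1$ is $E_{p,1}$.

Let $T\in Z_{p,q}$. With respect to any chosen slot $j$, this tensor lies in
$Z_{p,1}\ot\g^{\ot(q-1)}$. Hence
$\langle\Omega_jT,T\rangle\ge-\|T\|^2$ for each $j$, and the inequality follows by
summation. If $T\in E_{p,q}$, then $\Omega_jT=-T$ for all $j$. Taking $j=1$ gives
the first inclusion. Since $T\in Z_{p,q-1}\ot\g$, the equations for $j\le q-1$
give the second. By the first inclusion and Proposition~\ref{one}(i), the map
$\sigma\colon E_{p,q}\to E_{p-1,q-1}$ is injective. Now iterate.
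\end{proof}

Passing to transposes, we obtain parts (i) and (ii) of Theorem~\ref{main}. For
$q=0$ they are contained in \eqref{kostant}.

\section{The exponent attached to an Abelian ideal}\label{s:nil}

\begin{prop}\label{upper}
$S^{n(I)}V_I=0$ for every $I\in\Ab$.
\end{prop}
\begin{proof}
The vector $e_I$ is a multiple of $e_{I\cap\cH}$ in $A$. By
Lemma~\ref{height}(ii), it suffices to treat the ideals contained in $\cH$. This
set is stable under $I\mapsto I^*$. In view of \eqref{dual}, we must show the
following: if $I\subset\cH$, $q=n(I)$ and $p=\#I+q$, then
$V_I\not\subset\sigma^qE_{p,q}$. We use induction on $q$.

Assume that there is an equivariant map $T\colon V_I\to E_{p,q}$ with
$\sigma^qT=\mathrm{id}$. The map $\sigma^{q-1}T\colon V_I\to Z_{\#I+1,1}$ is
non-zero and is killed by $b$. Expand it as $\sum_Jc_J\varphi_J$ by
Lemma~\ref{phi}(i). At most one of the extensions $J$ is not contained in $\cH$,
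by Lemma~\ref{height}(iv), and for that one $b\varphi_J\ne0$. Consequently
$c_J\ne0$ for some $J\subset\cH$. This ideal has $n(J)=q-1$, which is already
impossible if $q=1$.

Let $q\geq2$. By Proposition~\ref{general}, $T$ takes values in
$E_{p,q-1}\ot\g$. Since $c_J\ne0$, the module $\sigma^{q-1}E_{p,q-1}$ has a
non-zero projection to $V_J$, and so it contains $V_J$. This contradicts the
induction hypothesis.
\end{proof}

For the converse we have to construct tensors. If $n(I)\ge2$,
Proposition~\ref{one} provides a unique equivariant map
\[
 U\colon V_I\to E_{\#I+1,1}\qquad\text{with}\qquad\sigma U=\mathrm{id}.
\]
We regard $U$ as defined on the sum of all such $V_I$. By Lemma~\ref{phi}(i),
$U(V_I)\subset\bigoplus_JV_J\ot\g$, where $J$ runs over the elementary
extensions of $I$. These satisfy $n(J)\ge n(I)-1$. So if $n(I)\ge3$, the
composition $(U\ot1)U$ is defined on $V_I$. The key point is that its values are
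skew-symmetric in the two new slots.

\begin{prop}\label{two}
If $n(I)\ge3$ and $p=\#I+2$, then $(U\ot1)U(V_I)\subset B_p\ot B_2$.
\end{prop}
\begin{proof}
We work with $\cL\ot\cL$, and write $t_j,\kappa_j$ for $t,\kappa$ in the $j$-th
factor. The algebra $R=\C[t_1^{\pm1},t_2^{\pm1}]$ acts on this $L$-module by
endomorphisms. For
$T\in B_p\ot\g\ot\g$, regarded as a $p$-chain of degree $p$ with coefficients in
$\cL^+\ot\cL^+$, we have
\begin{equation}\label{boundary2}
 -\partial T=(b_1T)\,t_1+(b_2T)\,t_2+(\sigma_1T)\,t_1\kappa_1+(\sigma_2T)\,t_2\kappa_2 .
\end{equation}
For $u\in V_I$, put
\[
 \zeta(u)=(Uu)_2\;t_1\kappa_1-(Uu)_1\;t_2\kappa_2 ,
\]
where the subscript tells in which factor the $\g$-slot of $Uu$ is placed. By
\eqref{boundary}, each of the two products has boundary
$-u\ot t_1\kappa_1\ot t_2\kappa_2$. So $\zeta(u)$ is a $(p-1)$-cycle of degree
$p$. Its coefficients lie in $\cL^+\ot\cL^+$, and also in the $L$-submodule
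$K=\cO\ot\cL+\cL\ot\cO$.

1. \emph{The map $H_*(K)\to H_*(\cL\ot\cL)$ is zero.}
Both modules are integrable. By the naturality in Lemma~\ref{demazure}, it
suffices to check the claim on $\g$-invariants. The middle term of
\[
 0\to\cO\ot\cO\to(\cO\ot\cL)\oplus(\cL\ot\cO)\to K\to0
\]
is acyclic. Hence $H_*(K)^\g\simeq\cO\ot\cO$ is a free $R$-module of rank one. It
is generated by the cycle $\zeta(1)$, defined by the formula above for the zero
ideal. We show that $\zeta(1)$ is a boundary in $\cL\ot\cL$.

Since $h\ge n(I)\ge3$, the invariant tensor
$T_0=(U\ot1)U(1)\in B_2\ot\g\ot\g$ is defined. The highest weights of $B_2$ have
the form $2\theta-\alpha$ with $\alpha\in\Pi$. The corresponding weight space of
$\operatorname{Sym}^2\g$ is spanned by the image of $e_\theta^2$ under
$e_{-\alpha}$, so it contains no highest vector. As $B_2$ is self-dual, it
follows that $T_0$ is skew in the last two slots. Therefore $b_1T_0=b_2T_0=0$ and
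$\sigma_1T_0=-\sigma_2T_0=U(1)$. By \eqref{boundary2}, $\zeta(1)=-\partial T_0$.

2. \emph{The cycle $\zeta(u)$ is a boundary in $\cL^+\ot\cL^+$.}
Since $\cL^-\ot\cL$ is acyclic, $H_*(\cL^+\ot\cL)\to H_*(\cL\ot\cL)$ is an
isomorphism. By step 1, the class of $\zeta(u)$ vanishes in
$H_{p-1}(\cL^+\ot\cL)$. It thus comes from
\[
 H_p(\cL^+\ot\cL^-)_p\simeq H_{p+1}(\cL^-\ot\cL^-)_p ,
\]
where the isomorphism holds because $\cL\ot\cL^-$ is acyclic.

Suppose $V_I$ occurs in this space. By Lemma~\ref{filtr},
$V_I\subset V_w\ot\cL^-_{-m_1}\ot\cL^-_{-m_2}$ for some dominant $w$ with
$l(w)=p+1$ and $d(w)=p+m_1+m_2$. Since $l(w)=l(w_I)+3$, Lemma~\ref{neighbour}
shows that $\lambda_w-|I|\notin\Delta\cup\{0\}$. So $V_I$ lies in the summand
$V_w\ot\g\ot\g$. Then $m_1,m_2\ge1$, the element $w$ is not minuscule, and
$\lambda_w-|I|$ is a sum of two roots. This contradicts Lemma~\ref{far}. As
$\zeta$ is equivariant, its class is zero.

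3. \emph{Conclusion.}
Choose an equivariant map $T\colon V_I\to\La^p(\g t)\ot\g\ot\g$ with
$-\partial T=\zeta$. Then $T$ takes values in $B_p\ot\g\ot\g$, and
\eqref{boundary2} gives
\[
 b_1T=b_2T=0,\qquad \sigma_1T=U,\qquad\sigma_2T=-U .
\]
These equations survive skew-symmetrisation in the last two slots, so we may
assume that $T$ is skew in them. Let $T'\colon V_I\to B_p\ot\g$ be obtained by
taking the bracket of these slots. By the Jacobi identity, $bT'=0$, so $T'$ maps
into $Z_{p,1}$. The Casimir eigenvalue on $V_I$ is $p-2$. Hence $T'=0$ by
Proposition~\ref{one}(i).

Thus $T$ maps into $E_{p,2}\subset B_p\ot B_2$. By Proposition~\ref{general}, it
also maps into $E_{p,1}\ot\g$. So does $(U\ot1)U$, and both maps become $U$ after
applying $\sigma$. Since $\sigma$ is injective on $E_{p,1}\ot\g$, we get
$(U\ot1)U=T$.
\end{proof}

\begin{prop}\label{lower}
If $q<n(I)$, then $S^qV_I\ne0$.
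\end{prop}
\begin{proof}
We may assume $q\ge1$. For $u\in V_I$, set $T_0=u$ and
$T_{k+1}=(U\ot1^{\ot k})T_k$ for $k<q$. By Lemma~\ref{phi}(i) and induction, $T_k$
lies in the sum of the spaces $V_J\ot\g^{\ot k}$, where $J$ is obtained from $I$
by $k$ elementary extensions. Such an ideal has $n(J)\ge n(I)-k>q-k$. Hence each
step is defined.

For $k\le q-2$, these ideals have $n(J)\ge3$. By Proposition~\ref{two}, $T_{k+2}$
lies in $B_2$ with respect to its two newest slots, and later steps do not touch
those slots. So $T_q$ lies in $B_2$ with respect to any two adjacent slots, which
means that $T_q\in B_{\#I+q}\ot B_q$. Also $bT_q=0$, by the definition of $U$.
Since $u\mapsto T_q$ is equivariant, $T_q\in E_{\#I+q,\,q}$. Finally,
$\sigma^qT_q=u$. By \eqref{dual}, $S^qV_{I^*}\ne0$. As $n(I^*)=n(I)$, we may
interchange $I$ and $I^*$.
\end{proof}

Theorem~\ref{main} is now proved. The vanishing part has the following
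consequence for ordinary commutative subalgebras.

\begin{cor}\label{torus}
Let $\mathfrak a\subset\g$ be a commutative subalgebra. Let $\mathfrak s$ be the
Lie algebra of a $q$-dimensional torus that commutes with $\mathfrak a$ and is
orthogonal to it. Then the line $\La^{\dim\mathfrak a}\mathfrak a$ lies in the
sum of the modules $V_I$ with $n(I)>q$.
\end{cor}
\begin{proof}
Let $a$ and $s$ span the top exterior powers of $\mathfrak a$ and $\mathfrak s$.
Then $T=(s\wedge a)\ot s$ belongs to $Z_{\dim\mathfrak a+q,\,q}$. The Killing form
is non-degenerate on $\mathfrak s$, so $\sigma^qT$ is a non-zero multiple of $a$.
Apply \eqref{dual} and Proposition~\ref{upper} to the isotypic components of $T$.
\end{proof}

\rem On a commutative subalgebra the Killing form has rank at most $\rk\g$. So
tensors coming from commutative subalgebras cannot detect $S^q$ when $q>\rk\g$.
The tensors of Proposition~\ref{lower} reach $q=h-1$.

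\section{Examples}\label{s:ex}

\subs{$\g=\mathfrak{sl}_N$}
A non-zero Abelian ideal is a Ferrers diagram in the upper right corner, with $a$
rows and $b$ columns, where $a+b\le N$. Then $(|I|,\theta^\vee)=a+b$. Hence
\[
 S^qV_I\ne0\quad\Longleftrightarrow\quad q\le N-a-b .
\]
The ideal commutes with a diagonal torus of dimension $N-a-b$, so the bound of
Corollary~\ref{torus} is attained. There are $2^{s-2}$ diagrams with $a+b=s$.
The number of simple $\g\oplus\mathfrak{sl}_2$-summands of $A$ with
$m=c(\lambda)$ is therefore $\sum_In(I)=2^N-1$.

\subs{$\g=\mathfrak{sp}_{2r}$}
The long positive roots are $2\varepsilon_k$, and there are $2^{k-1}$ ideals with
rootlet $2\varepsilon_k$ \cite{P}. For these, $n(I)=r+1-k$. Each of them commutes
with a torus of dimension $r-k$, so the bound is again attained. Here
$\sum_In(I)=2^{r+1}-1$.

\subs{$\g=\mathbf G_2$}
There is one Abelian ideal of each dimension $0,1,2,3$. The exponents are
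$4,3,2,1$, respectively.

\subs{$\g=\mathbf F_4$}
The list of rootlets in \cite{P} yields the following exponents for the sixteen
ideals.
\begin{center}
\begin{tabular}{c|cccccccccc}
$\#I$ & 0&1&2&3&4&5&6&7&8&9\\ \hline
$n(I)$ & 9&8&7&6&5&4,\,4&3,\,3&3,\,2,\,2&2,\,1,\,1&1
\end{tabular}
\end{center}
So the exponent is not a function of the dimension of the ideal. For instance,
$S^2$ kills exactly two of the three modules $V_I\subset\La^7\g$.

\subs{$\g=\mathbf E_n$, $n=6,7,8$}
Here $h=12,18,30$, and $n(I)$ is the height of the root $\tau(I)$. For
$I\subset\cH$ we have $n(I)=h-\#I$, by Lemma~\ref{height}(iii). For $\mathbf E_8$
and $I=\{\theta\}$, the theorem says that the part of $A$ of type
$\g\ot\C^2$ consists of exactly $29$ copies, obtained from the generators by
multiplying by $1,S,\dots,S^{28}$. It also says that $\g$ never occurs in $A$
together with a larger representation of $\mathfrak{sl}_2$.

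\begin{thebibliography}{CDSW}
\bibitem[CDSW]{CDSW} F.~Cachazo, M.~Douglas, N.~Seiberg, E.~Witten, Chiral rings
and anomalies in supersymmetric gauge theory, \emph{J. High Energy Phys.} (2002),
no.~12, 071.
\bibitem[CF]{CF} M.~Cederwall, G.~Ferretti, The chiral ring of $D=4$, $N=1$ SYM
with exceptional gauge groups, arXiv:2311.12119.
\bibitem[CP]{CP} P.~Cellini, P.~Papi, ad-nilpotent ideals of a Borel subalgebra,
\emph{J. Algebra} {\bf225} (2000), 130--141.
\bibitem[D]{D} M.~Demazure, A very simple proof of Bott's theorem,
\emph{Invent. Math.} {\bf33} (1976), 271--272.
\bibitem[EK]{EK} P.~Etingof, V.~Kac, On the Cachazo--Douglas--Seiberg--Witten
conjecture for simple Lie algebras, arXiv preprint, 2003.
\bibitem[FGT]{FGT} S.~Fishel, I.~Grojnowski, C.~Teleman, The strong Macdonald
conjecture and Hodge theory on the loop Grassmannian, \emph{Ann. of Math.}
{\bf168} (2008), 175--220.
\bibitem[GL]{GL} H.~Garland, J.~Lepowsky, Lie algebra homology and the
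Macdonald--Kac formulas, \emph{Invent. Math.} {\bf34} (1976), 37--76.
\bibitem[Ko1]{Ko1} B.~Kostant, Lie algebra cohomology and the generalized
Borel--Weil theorem, \emph{Ann. of Math.} {\bf74} (1961), 329--387.
\bibitem[Ko2]{Ko2} B.~Kostant, Eigenvalues of a Laplacian and commutative Lie
subalgebras, \emph{Topology} {\bf3}, suppl.~2 (1965), 147--159.
\bibitem[Ko3]{Ko3} B.~Kostant, The set of abelian ideals of a Borel subalgebra,
Cartan decompositions, and discrete series representations,
\emph{Int. Math. Res. Not.} (1998), no.~5, 225--252.
\bibitem[Ko4]{Ko4} B.~Kostant, Powers of the Euler product and commutative
subalgebras of a Lie algebra, \emph{Invent. Math.} {\bf158} (2004), 181--226.
\bibitem[Ku]{Ku} S.~Kumar, On the Cachazo--Douglas--Seiberg--Witten conjecture
for simple Lie algebras, \emph{J. Amer. Math. Soc.} {\bf21} (2008), 797--808.
\bibitem[P]{P} D.~Panyushev, Abelian ideals of a Borel subalgebra and long
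positive roots, \emph{Int. Math. Res. Not.} (2003), no.~35, 1889--1913.
\bibitem[Su]{Su} R.~Suter, Abelian ideals in a Borel subalgebra of a complex
simple Lie algebra, \emph{Invent. Math.} {\bf156} (2004), 175--221.
\bibitem[T]{T} C.~Teleman, Lie algebra cohomology and the fusion rules,
\emph{Comm. Math. Phys.} {\bf173} (1995), 265--311.
\bibitem[W]{W} E.~Witten, Chiral ring of $Sp(N)$ and $SO(N)$ supersymmetric gauge
theory in four dimensions, arXiv:hep-th/0302194.
\end{thebibliography}

\end{document}
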